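# Pouzet's conjecture in every arity, and when wqo implies bqo

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a hereditary class of finite structures in a finite relational signature. We prove that if $\mathcal C$ is well-quasi-ordered (wqo) with two labels, or merely with each finite number of constants, then it is wqo with labels from any wqo. Moreover, the countable structures with age in $\mathcal C$ are then better-quasi-ordered (bqo), even with labels from any bqo. This proves Pouzet's 1972 conjecture in every arity and extends Laver's theorem on countable chains to all such classes. Without labels or constants the picture is different. We construct a hereditary class of permutation graphs that is wqo but not bqo, and hereditary wqo classes of graphs with superexponential profile.

## 1. Introduction

Signatures are finite and relational, and "countable" includes finite. Structures are ordered by embeddability. The *age* of a structure is the class of finite structures that embed in it. The *profile* $\varphi_{\mathcal C}(n)$ counts the $n$-element members of $\mathcal C$ up to isomorphism.

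If elements are labelled by a quasi-order $Q$, embeddings must weakly increase labels. A class $\mathcal C$ is

- *2-wqo* if it is wqo with labels from a two-element antichain;
- *labelled wqo* if it is wqo with labels from every wqo, and *labelled bqo* if it is bqo with labels from every bqo ("hereditary wqo" and "hereditary bqo" in [PZ]);
- *pointed-wqo* if, for every $n$, the structures $(G,a_1,\dots,a_n)$ with $G\in\mathcal C$ and $n$ constants are wqo.

### Previous results

Pouzet [P1, P2] conjectured that hereditary 2-wqo classes are labelled wqo. For graphs this was proved in 2026, along a route proposed in [DRT]. Dumas and Lopez [DL] treated bounded clique-width. Duron, Mählmann and Toruńczyk [DMT] proved that hereditary 2-wqo graph classes have bounded clique-width, and hence at most exponential profile.

Better-quasi-ordering of countable structures was known for particular families. These include chains (Laver [La]), series-parallel orders and cographs (Thomassé [Th]), and binary structures with finitely many prime finite substructures (Delhommé [De], McKay [Mc]). Pouzet and Zaguia [PZ] added wqo hereditary classes of posets of width two, and listed the general problems addressed here.

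### New results

For a hereditary class $\mathcal K$, define a hereditary class $\operatorname{Tr}(\mathcal K)$ as follows. Take a finite rooted tree in which each internal node has at least two children, and put a member of $\mathcal K$ on the children of each internal node. The universe is the set of leaves. For leaves $y\ne z$, let $N(y,z)$ be the set of leaves below their lowest common ancestor. For each relation $R$ of $\mathcal K$, including equality, let $R^*(y,z,\bar x)$ say that $y\neq z$, that $\bar x$ lies in $N(y,z)$, and that the children of that ancestor leading to $\bar x$ satisfy $R$.

The **tame** classes form the smallest family of hereditary classes that contains the finite chains and is closed under:

- **(T1)** hereditary subclasses, finite unions, and quantifier-free redefinition of the relations on the same universe;
- **(T2)** adding a unary predicate in all possible ways;
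- **(T3)** $\mathcal K\mapsto\operatorname{Tr}(\mathcal K)$.

**Theorem 1.** *For a hereditary class $\mathcal C$ of finite structures, the following are equivalent.*

- (a) *$\mathcal C$ is pointed-wqo.*
- (b) *$\mathcal C$ is 2-wqo.*
- (c) *$\mathcal C$ is labelled wqo.*
- (d) *$\mathcal C$ is labelled bqo.*
- (e) *For every bqo $Q$, the $Q$-labelled countable structures with age contained in $\mathcal C$ are bqo.*
- (f) *$\mathcal C$ is tame.*

*Such a class has at most exponential profile.*

The implication (b)⇒(c) is Pouzet's conjecture, and (d)⇒(e) answers Problem 4 of [PZ]. The last sentence answers, in every arity, a 2003 question of Pouzet and Sobrani recorded in [PZ]. To my knowledge, the equivalence of (a), (d), (e) and (f) with (b) is new even for graphs.

One step of the proof has independent interest. Width, a version of clique-width for arbitrary arity, is defined in §2.

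**Theorem 2.** *The age of an $\omega$-categorical, monadically NIP structure has bounded width, and hence at most exponential profile.*

Combined with [BL1, Theorem 1.2], this shows that the profile of a homogeneous structure is either at most exponential or asymptotically greater than $(n/k)!$ for some $k$. This proves the growth-rate part of [BL1, Conjecture 1] for finite signatures.

The next two theorems answer Problems 2, 6 and 5 of [PZ] negatively.

**Theorem 3.** *Let $\alpha\in(0,1)$ be irrational. Let $\Gamma_\alpha$ be the graph on $\mathbb R/\mathbb Z$ in which distinct $s,t$ are adjacent when $s+t\in[0,\alpha)$. Its age consists of permutation graphs, and is wqo but not bqo.*

**Theorem 4.** *For every function $\varepsilon(n)\to0$ there is a hereditary wqo class of graphs whose profile is at least $n^{\varepsilon(n)n}$ for all large $n$.*

Problem 3 of [PZ] asks whether two constants suffice in (a). We do not settle this, nor Problem 1 of [PZ].

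Besides standard tools, we use theorems of Braunfeld and Laskowski and of Kříž, stated as Facts A and B. The plan of passing through monadic NIP and well-linked sets comes from [DMT], and the use of nested trees is inspired by [DL]. Their results are not used.

## 2. Modules

Fix $r\ge2$ bounding the arities of the class under study. Let $T(X)$ be the set of nonempty partial maps $[r]\to X$, called *partial tuples*. The notation $ab$ means the union of partial maps with disjoint domains, where a factor may be empty.

A *$k$-structure* is a pair $(V,\lambda)$ with $\lambda:T(V)\to[k]$, such that the *colour* $\lambda(a)$ determines the domain of $a$. Embeddings are colour-preserving injections. We regard a relational structure as a $k$-structure by colouring $a$ with its atomic type $\chi(a)$.

For $X\subseteq V$ and $a,a'\in T(X)$, write $a\equiv_Xa'$ if $\lambda(ab)=\lambda(a'b)$ for every $b$ in $V\setminus X$, including the empty one. Let $w(X)$ be the number of equivalence classes. A finite structure has *width* at most $m$ if its universe can be split recursively in two, down to singletons, with $w(X)\le m$ for every set $X$ that occurs.

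A set $D$ is a *module* if $\lambda(a)=\lambda(a')$ implies $a\equiv_Da'$ for all $a,a'\in T(D)$. These are Fraïssé's intervals.

**Lemma 2.1.** *The intersection of two modules is a module. If modules $D_j$ all contain a set $R$ with $\lambda(T(R))=\lambda(T(\bigcup D_j))$, then $\bigcup D_j$ is a module.*

*Proof.* Let $a,a'\in T(D_1\cap D_2)$ have the same colour. Write a tuple outside $D_1\cap D_2$ as $b_1b_2$, with $b_1$ in $D_1\setminus D_2$ and $b_2$ outside $D_1$. Then $D_2$ gives $\lambda(ab_1)=\lambda(a'b_1)$, and $D_1$ gives $\lambda(ab_1b_2)=\lambda(a'b_1b_2)$.

For unions it suffices to treat two modules. Choose $\sigma(a)\in T(R)$ with the colour of $a$, depending only on that colour, and put $\sigma(\emptyset)=\emptyset$. Let $a=a_1a_2$ with $a_1$ in $D_1$ and $a_2$ in $D_2\setminus D_1$. For $b$ outside both sets, $\lambda(ab)=\lambda(\sigma(a_1)a_2b)$. Taking $b$ empty shows that $\sigma(a_1)a_2\in T(D_2)$ has the colour of $a$. Hence $\lambda(ab)=\lambda(\sigma(a)b)$. ∎

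**Lemma 2.2.** *Let $\mathcal C$ be a hereditary pointed-wqo class of finite $k$-structures, and fix $k',m$. Let $\mathcal C'$ consist of the $k'$-structures $(Y,\mu)$ for which there is $(Y\sqcup B,\lambda)\in\mathcal C$ with $|B|\le m$ such that $a\equiv_Ya'$ implies $\mu(a)=\mu(a')$. Then $\mathcal C'$ is hereditary and pointed-wqo.*

*Proof.* Heredity is clear. Name the elements of $B$ by additional constants. Then $\mu(a)$ is computed from the values $\lambda(ab)$, with $b$ in $B$, by one of finitely many rules. Between structures with the same rule, an embedding that preserves the constants preserves $\mu$. ∎

For $X\subseteq X'$, write $X\prec X'$ if $\lambda(a)=\lambda(a')$ implies $a\equiv_{X'}a'$ for all $a,a'\in T(X)$. The next lemma finds a module inside every long chain of such approximate modules.

**Lemma 2.3.** *For every hereditary pointed-wqo class $\mathcal C$ of finite $k$-structures there is $L$ with the following property. Suppose that $(V,\lambda)$ has age contained in $\mathcal C$, and*
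$$X_0\prec X_1\prec\dots\prec X_L,\qquad \lambda(T(X_0))=\lambda(T(X_L)).$$
*Then some module $D$ satisfies $X_0\subseteq D\subseteq X_L$.*

*Proof.* Let $\lambda(a)=\lambda(a')$. Call $b$ a *minimal separator* of $a,a'$ if $\lambda(ab)\ne\lambda(a'b)$ and no proper restriction of $b$ has this property. Starting from a set $U$, add in each round the entries of all minimal separators of pairs in the current set. The union $\operatorname{cl}(U)$ of all rounds is a module.

Put $m=kr+1$. The property $v\in\operatorname{cl}(\{u_1,\dots,u_m\})$ is witnessed in a finite substructure and is preserved by embeddings. Since $\mathcal C$ is wqo with $m+1$ constants, the minimal witnesses have size at most some $N$. So the closure of at most $m$ elements is reached in $N$ rounds. Set $L=rN$.

Let $b$ be a minimal separator of $a,a'\in T(X_i)$, where $i+r\le L$. It has at most $r-1$ entries, so it misses $X_{j+1}\setminus X_j$ for some $i\le j<i+r$. Write $b=b'b''$ with $b'$ in $X_j$ and $b''$ outside $X_{j+1}$. If $b''$ were nonempty, minimality would give $\lambda(ab')=\lambda(a'b')$, and then $X_j\prec X_{j+1}$ would give $\lambda(ab)=\lambda(a'b)$. Thus $b$ lies in $X_{i+r}$.

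Choose $R\subseteq X_0$ of size at most $kr$ realizing all colours of $T(X_0)$. For each $v\in X_0$, the module $\operatorname{cl}(R\cup\{v\})$ lies in $X_L$. By Lemma 2.1, the union of these modules is the required $D$. ∎

## 3. Pointed-wqo ages are monadically NIP

A theory is *monadically NIP* if all expansions of its models by unary predicates are NIP. We work in a large saturated model and use only the following.

**Fact A** (Braunfeld–Laskowski [BL1, Theorem 1.1, as corrected]; see also [BL2, §2.1]). *If a complete theory is not monadically NIP, there are a formula $\phi$, tuples $a_s,b_t$ and single elements $c_{st}$ ($s,t\in\mathbb Q$) such that*
$$\phi(a_{s'},b_{t'},c_{st})\iff(s',t')=(s,t).\tag{1}$$
*If it is monadically NIP, it has these two properties.*

- **(DP)** *Given two mutually indiscernible sequences and an element $v$, one of the sequences is indiscernible over $v$.*
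- **(TR)** *A sequence without endpoints that is indiscernible over each element of a set $B$ is indiscernible over $B$.*

The idea of the next lemma goes back to Pouzet.

**Lemma 3.1.** *An infinite pointed-wqo age $\mathcal C$ is the age of an $\omega$-categorical structure $M$ in which every formula is equivalent to an existential formula.*

*Proof.* Take a countable $M$ of age $\mathcal C$ that is existentially closed among structures with age contained in $\mathcal C$.

Let $\phi(\bar x)$ be existential. Say that a finite $(G,\bar g)$ *forbids* $\phi$ if no extension of $G$ in $\mathcal C$ satisfies $\phi(\bar g)$. By compactness and existential closedness, $M\models\neg\phi(\bar a)$ if and only if some structure forbidding $\phi$ embeds in $(M,\bar a)$. There are finitely many minimal such structures, so $\neg\phi$ is equivalent to an existential formula. By induction, so is every formula.

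Hence the type of an $n$-tuple $\bar a$ is determined by the age of $(M,\bar a)$. This age is an ideal in the wqo of $n$-pointed members of $\mathcal C$. It is a maximal ideal: a member of a larger ideal embeds in an extension of $(M,\bar a)$ with age in $\mathcal C$ by compactness, and hence in $(M,\bar a)$. A wqo has finitely many maximal ideals, so the Ryll-Nardzewski theorem applies. ∎

**Proposition 3.2.** *This structure $M$ is monadically NIP.*

*Proof.* Suppose (1) holds, with any parameters absorbed into $a_s$. Write $\phi=\exists\bar z\,\psi$ with $\psi$ quantifier-free. Choose tuples $e_{st}=(a_s,b_t,c_{st},\bar z_{st})$ satisfying $\psi$, and let $\ell$ be their length. By the product Ramsey theorem and compactness, we may take $s,t\in\mathbb Z$ and assume that the type of $(e_{s_1t_1},\dots,e_{s_nt_n})$ depends only on the order types of $(s_i)$ and $(t_i)$.

**A periodic band.** Put $h=2\ell^3$. Let $B_i$ be the set of entries of the tuples $e_{i,i+\delta}$ with $0\le\delta\le h$. The shift $e_{st}\mapsto e_{s+1,t+1}$ induces a type-preserving permutation $\tau$ of $\bigcup B_i$. Moreover,
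$$\operatorname{tp}(u,v)=\operatorname{tp}(u,\tau v)\quad\text{for $u$ in $\bigcup_{j\le i}B_j$ and $v$ in $\bigcup_{j>i+h}B_j$.}\tag{2}$$
By (2), every finite orbit of $\tau$ is a fixed point. Let $F$ be the set of fixed points, which lies in every $B_i$. The remaining set $P$ is a finite union of infinite orbits. Choose a representative $u\in B_0$ of each, and give $\tau^iu$ *level* $i$.

For $u\in T(P)$, let $\lambda(u)$ be the function sending each partial tuple $v$ in $P\cup F$, possibly empty, to the eventual value of $\chi(u\,\tau^nv)$ as $n\to\infty$. This is defined by (2), and $\lambda(\tau u)=\lambda(u)$. Also by (2), $\lambda(u)$ is unchanged when a gap greater than $h$ between the levels of $u$ is widened. So $\lambda$ takes finitely many values.

Finitely many tuples $v$ distinguish these values. For any finite $Y\subseteq P$, distant shifts of these tuples can serve as the set $B$ in Lemma 2.2. So the age of $(P,\lambda)$ is pointed-wqo.

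Let $X_j$ be the set of elements of level at most $jh$. By (2), $X_j\prec X_{j+1}$ in $(P,\lambda)$. Every colour occurs in $X_0$. Lemma 2.3 gives a module $D$ with $X_0\subseteq D\subseteq X_L$. Replace $D$ by $\bigcap_{n\ge0}\tau^nD$, which is a finite intersection of modules containing $X_0$. Now $D\subseteq\tau D$.

**Time.** Define the *time* of $u\in P$ by $\theta(u)=\min\{n\in\mathbb Z:u\in\tau^nD\}$. Then $\theta(\tau u)=\theta(u)+1$. If $a$ lies in the module $\tau^nD$ and $b$ lies outside it, then
$$\lambda(a\,\tau b)=\lambda((\tau^{-1}a)\,b)=\lambda(ab).$$
So *every* gap between times can be widened without changing atomic types over $F$. It follows that the atomic type over $F$ of a finite tuple from $P$ depends only on the orbits of its entries and the relative order of their times.

**The contradiction.** Fix $0\le\delta\le h$. Join two entries of $e_{0\delta}$ in $P$ if their times differ by at most one, and call the components *clusters*. Applying $\tau$ to a union of clusters preserves the order of times, and therefore preserves $\psi$.

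Shift the clusters that meet $a_0$. If none of them met $b_\delta$ or $c_{0\delta}$, we would obtain $\phi(a_1,b_\delta,c_{0\delta})$, contrary to (1). So some cluster meets $a_0$ and one of $b_\delta,c_{0\delta}$. Likewise some cluster meets $b_\delta$ and one of $a_0,c_{0\delta}$. Since $c_{0\delta}$ is a single element, some cluster meets both $a_0$ and $b_\delta$.

Thus $|\theta(u)-\theta(v)-\delta|<\ell$ for some entries $u$ of $a_0$ and $v$ of $b_0$. Fewer than $2\ell^3$ integers $\delta$ have this property, a contradiction. ∎

## 4. Bounded width: proof of Theorem 2

### 4.1. Large width gives a well-linked set

Call $W\subseteq V$ *well-linked* if $w(X)\ge\min(|W\cap X|,|W\setminus X|)$ for every $X\subseteq V$. To find such sets in arbitrary arity, we replace $w$ by the cut-rank of a Hessian matrix.

**Lemma 4.1.** *For fixed $k,r,n$, every finite $k$-structure of sufficiently large width has a well-linked set of size $n$.*

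*Proof.* We first note the following.

(∗) If finitely many real polynomials of degree at most $r$ have Jacobian of rank at most $m$ everywhere, their span has dimension at most $\binom{m+r}{r}$.

Indeed, take a point of maximal rank. By the constant rank theorem, some affine subspace $E$ of dimension at most $m$ through it has locally the same image under the polynomial map as the whole space. A linear combination that vanishes on $E$ therefore vanishes on an open set, and is zero. So restriction to $E$ is injective on the span, which proves (∗).

Take variables $x_{v,i}$ for $v\in V$ and $i\in[r]$, and put
$$P=\sum_{a\in T(V)}\lambda(a)x^a,\qquad x^a=\prod_{i\in\operatorname{dom}a}x_{a(i),i}.$$
Let $H$ be the Hessian of $P$, over the field of rational functions. Let $f(X)$ be the rank of its submatrix with rows $X\times[r]$ and columns $(V\setminus X)\times[r]$. As the cut-rank of a symmetric matrix, $f$ is symmetric and submodular. Also $f(\{v\})\le r$.

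Fix $X$, and write $y$ for the variables outside $X$. Then $P=p_\emptyset(y)+\sum_{a\in T(X)}x^ap_a(y)$, and $p_a=p_{a'}$ if and only if $a\equiv_Xa'$. Let $s$ be the dimension of the span of the $p_a$ with $a\in T(X)$. Their coefficients lie in $\{0,\dots,k\}$, so
$$f(X)\le s\le w(X)\le(k+1)^s.$$
For each real point $\eta$, apply (∗) to the polynomials $(\partial P/\partial y_j)(x,\eta)$. Their span has dimension at most $m=\binom{f(X)+r}{r}$. Reading off coefficients, the Jacobian of $(p_a)$ at $\eta$ has rank at most $m$. A second application of (∗) gives $s\le\binom{m+r}{r}$. Thus $w$ is bounded by a function of $f$.

We finish with the greedy argument of Oum and Seymour [OS]. Suppose there is no well-linked $n$-set. It suffices to split any $X$ with $|X|\ge2$ and $f(X)\le r(n+1)$ into two nonempty sets that obey the same bound.

If $f(X)\le rn$, split off a point. Otherwise, the matrix defining $f(X)$ has $n$ independent columns belonging to distinct elements. Let $W\subseteq V\setminus X$ be the set of these elements. Some $Z$ has $f(Z)\le w(Z)<\min(|W\cap Z|,|W\setminus Z|)$. Now $f(X\cup Z)\ge|W\setminus Z|>f(Z)$, so submodularity gives $f(X\cap Z)<f(X)$. Symmetrically, $f(X\setminus Z)<f(X)$. Both sets are therefore proper subsets of $X$, and they form the required split. ∎

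### 4.2. Indiscernibles give cuts with finitely many types

We work in a large saturated model of a monadically NIP theory. A *line* is an indiscernible sequence of distinct elements, indexed by a dense subset of an open real interval. When speaking of intervals we identify terms with their indices. We write $I_U$ for the part of $I$ in an interval $U$.

Given a line $I$ and an element $v$, call an open interval $U$ *bad* if $I_U$ is not indiscernible over $v$. By (DP), any two bad intervals meet. Every bad interval contains the closure of a bounded bad interval. So all bad intervals have a common point. Fix one, and call it the *position* of $v$ on $I$. The position of a term of $I$ is its index. By (TR):

**(P)** If an open interval $U$ contains no position of an element of $B$, then $I_U$ is indiscernible over $B$. If a closed interval between two terms contains none, these terms have the same type over $B$.

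The second sentence follows by applying the first to finite subsets of $B$.

**Lemma 4.2.** *Suppose that $U$ is open and $I_U$ is not indiscernible over $v$. Then there are $a<a'$ in $I_U$ such that $\operatorname{tp}(a/Ev)\ne\operatorname{tp}(a'/Ev)$ for every $E\subseteq I$ with infinitely many terms before $a$ and infinitely many after $a'$.*

*Proof.* Moving one entry at a time, we find increasing tuples $(\bar p,a,\bar q)$ and $(\bar p,a',\bar q)$ in $I_U$ with different types over $v$. By (P), the position of $v$ lies in $[a,a']$. Again by (P), the part of $I$ before $a$ is indiscernible over $v,a,a',\bar q$. So $\bar p$ can be replaced by a tuple from $E$. Then do the same with $\bar q$. ∎

**Lemma 4.3.** *Let $I$ be a line indexed by $\mathbb R$. If all its increasing $14$-tuples have the same type over $v$, then $I$ is indiscernible over $v$.*

*Proof.* Suppose not, and take $a<a'$ from Lemma 4.2. Let $S$ consist of $a,a'$, six earlier terms and six later terms. By (P), a final segment of $I$ is indiscernible over $v$. An automorphism fixing $v$ carries fourteen of its terms to $S$. Hence there is a countable line $J$, indiscernible over $v$, that contains $S$ in the same order.

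Choose an open interval $U$ of $J$ containing $a,a'$ and no other member of $S$. Call $p\in I$ *active* if $J_U$ is not indiscernible over $p$. By (TR), $a$ and $a'$ have the same type over $v$ together with all inactive terms. So on one side of $[a,a']$, say the right, all but finitely many terms of $I$ are active.

The six members of $S$ on that side are the endpoints of three disjoint closed intervals of $I$. Choose two infinite subsets of $J\setminus S$, one on each side of $U$, so that the positions on $I$ of each subset meet at most one of the three intervals. Let $E$ be their union. One of the intervals, say $[s,s']$, contains no position of an element of $E$.

Choose an active $p\in(s,s')$ that is not the position of any term of the countable line $J$. Lemma 4.2, applied to $J$, $U$ and $p$, gives $q\in J_U$ with
$$\operatorname{tp}(q/Ep)\ne\operatorname{tp}(a/Ep).$$
One of the intervals $[s,p]$ and $[p,s']$ of $I$, say the first, contains no position of an element of $E\cup\{a,q\}$. By (P), $p$ and $s$ have the same type over that set. Hence $\operatorname{tp}(q/Es)\ne\operatorname{tp}(a/Es)$. But $E\cup\{s\}$ consists of terms of $J$ outside $U$, so this contradicts the indiscernibility of $J$. ∎

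**Lemma 4.4.** *Assume also that the theory is $\omega$-categorical. Let $I$ be a line indexed by $\mathbb R$, and let $A$ be the set of elements over which $I$ is not indiscernible. Then $w(A)$ is finite.*

*Proof.* Otherwise, start with an infinite set of pairwise inequivalent members of $T(A)$ with the same atomic type. At step $j$, choose $z_j$ outside $A$ such that $\chi(\,\cdot\,z_j)$ is not constant on the current set. Keep an infinite subset on which it is constant, and pick $u_j$ with a different value. After passing to a subsequence, there are $\beta\ne\gamma$ with
$$\chi(u_jz_j)=\beta,\qquad\chi(u_jz_i)=\gamma\quad(i<j).\tag{3}$$

By Lemma 4.3, some $28r$ terms of $I$ witness, through $14$-tuples, that every entry of $u_j$ is in $A$. By (TR), $I$ is indiscernible over the union of all the $z_i$. Moving each $u_j$ by an automorphism that fixes this union, we may assume that the same $28r$ terms work for all $j$. By $\omega$-categoricity, this is a first-order condition on $u_j$ over these terms.

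By Ramsey's theorem and compactness, extract from $(u_j,z_j)$ a sequence $(u'_j,z'_j)_{j\in\mathbb Q}$ indiscernible over $I$. It satisfies (3), every entry of $u'_0$ is in $A$, and $I$ and $J=(z'_j)$ are mutually indiscernible. By (3), $J$ is not indiscernible over $u'_0$. By (TR), it is not indiscernible over some entry $v$ of $u'_0$. Neither is $I$, contrary to (DP). ∎

**Proof of Theorem 2.** Suppose the width is unbounded. By Lemma 4.1, there are finite substructures $G_n$ with well-linked sets $W_n$ of size $n$. There are finitely many types of each length. So Ramsey's theorem and compactness give an indiscernible sequence $I+I'$, with both halves indexed by $\mathbb R$, in which every finite subtuple has the type of a tuple of distinct elements of some $W_n$.

Take $A$ from Lemma 4.4. Then $I\subseteq A$ and $I'\cap A=\emptyset$. Choose $m=w(A)+1$ terms from each half. They belong to a well-linked set in a copy $G$ of some $G_n$. Computing $w$ within $G$, we get $m\le w_G(A\cap G)\le w(A)$, a contradiction.

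For the profile, note that for disjoint $X,Y$ the $\equiv_{X\cup Y}$-class of $ab$ is determined by the $\equiv_X$-class of $a$ and the $\equiv_Y$-class of $b$. So an $n$-element structure of bounded width is described by a binary tree with $n$ leaves and node labels from a fixed finite set. There are $2^{O(n)}$ such trees. ∎

A hereditary wqo class is a finite union of ages. Combining Theorem 2 with §3 gives:

**Corollary 4.5.** *Every hereditary pointed-wqo class has bounded width and at most exponential profile.*

## 5. From bounded width to tameness

Fix $k$ throughout this section.

### 5.1. Operations

Let $\mathcal P$ be a partition of $V$ in which each part $Z$ has a colouring $c_Z:T(Z)\to[k]$. For $a\in T(V)$, let $\pi(a)\in T(\mathcal P)$ record the part containing each entry. Let $\gamma(a):\operatorname{dom}a\to[k]$ record, at $i$, the colour of the subtuple of $a$ that lies in the part containing $a(i)$.

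An *operation* on $\mathcal P$ is a function $\Theta(\pi,\gamma)\in[k]$, defined for all $\pi\in T(\mathcal P)$ and $\gamma:\operatorname{dom}\pi\to[k]$. It is a structure on $\mathcal P$ in a fixed finite signature. For a hereditary class $\mathcal K$ of operations, the coloured partition is a *$\mathcal K$-partition* of $(V,\lambda)$ if some $\Theta\in\mathcal K$ satisfies
$$\lambda(a)=\Theta(\pi(a),\gamma(a))\quad\text{for all }a\in T(V).$$
This property survives restriction to a subset of $V$.

**Lemma 5.1.** *For every tame class $\mathcal K$ of operations there is a tame $\mathcal K'$ with the following property. Let the nodes $x$ of a finite rooted tree carry nonempty coloured sets $(V_x,c_x)$, such that the children of each internal node $x$ form a $\mathcal K$-partition of $(V_x,c_x)$. Suppose that the nodes are of at most three kinds, and that $c_x$ is a restriction of $c_y$ whenever $x$ is below $y$ and of the same kind. Then the leaves form a $\mathcal K'$-partition of the root.*

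*Proof.* If $x$ is below $y$, then on $T(V_x)$ the colouring $c_y$ is a function of $c_x$. The function can be chosen to depend only on $x$ and the kind of $y$. So each node has at most three such functions.

Label each leaf with its functions. Label the children of each branching node $y$ with their kinds and with the functions of $y$. Suppressing nodes with one child gives a finitely labelled member of $\operatorname{Tr}(\mathcal K^+)$, where $\mathcal K^+$ is $\mathcal K$ with finitely many labels.

Given $a$, we compute $c_y(a)$ for all nodes $y$ containing $a$. This value depends only on the kind of $y$. If $a$ lies in a leaf, apply the functions of that leaf to its colour. Otherwise, the lowest node $y$ containing $a$ is the lowest common ancestor of two entries of $\pi(a)$. Split $a$ among the children of $y$ and compute the colours of the pieces recursively. Then apply the operation at $y$, followed by the functions of $y$.

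This computation uses only $\gamma(a)$ and the atomic type of $\pi(a)$ in the labelled tree structure. So it is a quantifier-free definition of a suitable operation, with a default value on unrealized inputs. ∎

### 5.2. Terms

A *code* for $X\subseteq V$ is a map $c:T(X)\to[k]$ such that $c(a)=c(a')$ implies $a\equiv_Xa'$. It is *exact* if the converse also holds.

A *term* for $(V,\lambda)$ is a finite rooted binary tree with the following data.

- Each node $x$ has a set $V_x$, possibly empty, and a code $c_x$ for it. The root $o$ has $(V,\lambda)$.
- The set at an internal node is the disjoint union of the sets at its two children.
- Each node $x$ with parent $y$ has a map $e_x:[k]\to[k]$ such that $c_y=e_xc_x$ on $T(V_x)$.

For $x$ below or equal to $y$, let $e_{xy}$ be the composite of these maps. Let $\operatorname{rk}(x,y)$ be the size of its image on all of $[k]$. A *$\rho$-term* is a term with $\operatorname{rk}(x,o)\ge\rho$ for every internal $x$.

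A term is *exact* if its internal codes are exact. **Every $\rho$-term can be made an exact $\rho$-term without changing its tree, its sets or its leaf codes.** For internal $x$, let $q_x:[k]\to[k]$ send the codes of each $\equiv_{V_x}$-class to one of them, and fix unused values. For leaves let $q_x$ be the identity. Note that $q_o$ is also the identity. Replace $c_x$ by $q_xc_x$ and $e_x$ by $q_ye_x$, where $y$ is the parent of $x$. Tuples equivalent in $V_x$ are equivalent in $V_y$, so $q_ye_xq_x=q_ye_x$. Hence the result is a term with the same maps $e_{xo}$.

A *$\mathcal K$-refinement* of a term is a $\mathcal K$-partition of $(V,\lambda)$ in which each part is a subset of a leaf set, coloured by the restriction of that leaf's code.

**Proposition 5.2.** *Let $1\le\rho\le k$. For every hereditary pointed-wqo class $\mathcal C$ of finite $k$-structures there is a tame $\mathcal K$ such that every $\rho$-term for a member of $\mathcal C$ has a $\mathcal K$-refinement.*

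*Proof.* We use downward induction on $\rho$, for all classes simultaneously.

If $\rho=k$, then $e_{xo}$ is bijective for every internal $x$, so $\lambda$ is a code for $V_x$. Colour the internal nodes by $\lambda$ and discard empty nodes. The colouring of each internal node is determined by the codes of its children, through an operation on at most two points. These operations form a tame class, being definable in labelled chains. Apply Lemma 5.1, with internal nodes and leaves as the two kinds.

Now let $\rho<k$. The *depth* of a $\rho$-term is the largest $d$ for which there are internal nodes $x_0,\dots,x_d$, each below the next, with $\operatorname{rk}(x_i,x_{i+1})=\rho$. A single leaf has depth $0$.

**Step 1: the assertion holds for exact $\rho$-terms of any fixed depth $d$.** We use induction on $d$, again for all classes.

Prune the term at the highest internal nodes $y$ with $\operatorname{rk}(y,o)=\rho$, making them leaves. The result is a $(\rho+1)$-term, so it has a $\mathcal K_1$-refinement for a fixed tame $\mathcal K_1$. If $d=0$, nothing was pruned and we are done.

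Since $c_y$ is exact, at most $k^2$ tuples outside $V_y$ distinguish its values. By Lemma 2.2, all the structures $(V_y,c_y)$ lie in one hereditary pointed-wqo class. Exactness also shows that for $X\subseteq V_y$, the relation $\equiv_X$ is the same in $(V_y,c_y)$ as in $(V,\lambda)$. So the subtree at $y$ is an exact $\rho$-term for $(V_y,c_y)$. Its depth is less than $d$, because any chain in it extends by $o$. It therefore has a $\mathcal K_2$-refinement for a fixed tame $\mathcal K_2$.

Restrict this refinement to each part of the first refinement that lies in $V_y$. Lemma 5.1, applied to the resulting tree of height two, completes Step 1.

**Step 2: reducing the depth.** Let $t$ be a $\rho$-term for $(V,\lambda)\in\mathcal C$. Call a coloured set $(Z,c)$

- *old* if it is a restriction of a leaf of $t$;
- *new* if $Z\ne V$ and $c$ is a function of $\lambda$ on $T(Z)$.

Among the $\rho$-terms for $(V,\lambda)$ whose leaves are all old or new, choose one with the fewest nodes, and make it exact. We claim that its depth is at most $(k+1)L$, with $L$ from Lemma 2.3.

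First, $V_x\neq V$ for every internal $x\ne o$. Otherwise we could keep only the subtree at $x$, composing its root code and the two incoming maps with $e_{xo}$.

Next, suppose that $\operatorname{rk}(x,y)=\rho$ for internal nodes $x,y$. Then $e_{xy}$ and $e_{xo}=e_{yo}e_{xy}$ have the same rank, and hence the same kernel. Tuples in $V_x$ with equal $\lambda$ thus have equal $c_y$. So $V_x\prec V_y$.

Suppose the claim fails, and take a longer chain. The sets $\lambda(T(V_{x_i}))$ increase at most $k$ times. So they are constant over $L$ consecutive steps that end below the root. Lemma 2.3 gives an internal node $x$ and a module $D$ with
$$V_x\subseteq D\ne V,\qquad\lambda(T(D))=\lambda(T(V_x)).$$
For $a\in T(D)$ choose $\sigma(a)\in T(V_x)$ with the same colour, depending only on that colour. Extend $\sigma$ by $\sigma(ab)=\sigma(a)b$ for $a$ in $D$ and $b$ outside $D$. Since $D$ is a module, $\lambda\sigma=\lambda$.

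Delete all nodes strictly below $x$. For the remaining nodes, keep the maps $e_y$ and put
$$V'_y=\begin{cases}V_y\cup D&\text{if $y$ is $x$ or above $x$},\\V_y\setminus D&\text{otherwise,}\end{cases}\qquad c'_y=c_y\sigma.$$
Let $u$ lie in $V'_y$ and $v$ outside it. Then $\sigma u$ lies in $V_y$ and $\sigma v$ lies outside it. Also $\sigma(uv)=\sigma(u)\sigma(v)$, because $D$ lies on one side. Hence $c'_y(u)=c'_y(u')$ implies
$$\lambda(uv)=\lambda(\sigma u\,\sigma v)=\lambda(\sigma u'\,\sigma v)=\lambda(u'v).$$
So each $c'_y$ is a code, and we have a smaller $\rho$-term. Its leaf $x$ is new, and its other leaves are restrictions of previous leaves. This contradicts minimality and proves the claim.

**Step 3: iteration.** By Steps 1 and 2, there is a tame $\mathcal K_3$, independent of $t$, such that $(V,\lambda)$ has a $\mathcal K_3$-partition into old and new parts. We may assume that the new parts are coloured by $\lambda$ itself. To arrange this, label each with the function that computes its colouring from $\lambda$, and absorb these functions into the operation using (T1) and (T2).

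For each new part $Z$, intersecting all sets of $t$ with $Z$ gives a $\rho$-term for the substructure on $Z$. Repeat the construction there. The process ends because new parts are proper subsets. In the resulting tree, the internal nodes are coloured by $\lambda$ and the leaves are old. Lemma 5.1 gives the required refinement. ∎

**Corollary 5.3.** *Every hereditary pointed-wqo class is tame.*

*Proof.* By Corollary 4.5, choose $k$ bounding both the width and the number of atomic types of partial tuples. A width decomposition, equipped with exact codes, gives a $1$-term with singleton leaves. By Proposition 5.2, the singletons form a $\mathcal K$-partition for a fixed tame $\mathcal K$. Label each point with its code. The original relations are then quantifier-free definable from the operation and the labels. ∎

## 6. Proof of Theorem 1

A *bad array* in a quasi-order $Q$ is a locally constant map $g:[A]^\omega\to Q$, with $A\subseteq\omega$ infinite, such that $g(X)\not\le g(X\setminus\{\min X\})$ for all $X$. A quasi-order is bqo if it has no bad array.

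A class of structures is *well-behaved* if the following holds for every quasi-order $Q$. Given a bad array $g$ of $Q$-labelled members, defined on $[A]^\omega$, there are an infinite $A'\subseteq A$ and a bad array $g':[A']^\omega\to Q$ such that each $g'(X)$ is a label of $g(X)$. A well-behaved class is bqo with labels from any bqo.

**Fact B** (Kříž [Kr]; see also [Mc]). *The countable chains are well-behaved. Let $\mathcal O$ be a well-behaved class of structures. Then the rooted trees of height at most $\omega$, with a member of $\mathcal O$ on the children of each node, are well-behaved. Here embeddings are injective, preserve lowest common ancestors, and induce an $\mathcal O$-embedding from the children of each node to the children of its image.*

Write $\mathcal K^\omega$ for the class of countable structures with age contained in $\mathcal K$.

**Proposition 6.1.** *If $\mathcal K$ is tame, then $\mathcal K$ is labelled wqo and $\mathcal K^\omega$ is well-behaved.*

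*Proof.* Both properties hold for chains, by Higman's lemma and Fact B.

Operations (T1) and (T2) clearly preserve labelled wqo. They also preserve the second property. For redefinitions, compactness shows that every countable structure with age in the image of $\mathcal K$ is the image of a member of $\mathcal K^\omega$, so bad arrays lift. For unions, an age contained in $\mathcal K_1\cup\mathcal K_2$ is contained in one of them, and the Galvin–Prikry theorem makes the choice constant on a subarray. For (T2), use labels in $Q\times\{0,1\}$, with $0$ and $1$ incomparable, and make the second coordinate of $g'$ constant in the same way.

Now suppose that $\mathcal K$ has both properties, and consider $\operatorname{Tr}(\mathcal K)$.

*Finite structures.* Let $Q$ be wqo, and take a minimal bad sequence of $Q$-labelled members of $\operatorname{Tr}(\mathcal K)$. All but finitely many terms have at least two elements. By Nash-Williams' usual argument, the substructures below the children of their roots form a wqo $Q'$. Each such term is a $Q'$-labelled member of $\mathcal K$. An embedding between two of these gives an embedding between the terms, a contradiction.

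*Countable structures.* We decompose along branches, as in [Mc]. Let $\mathcal O$ consist of countable chains of nonempty blocks, where each block is a member of $\mathcal K^\omega$ with one marked element. Applying the definition twice shows that $\mathcal O$ is well-behaved.

Let $H\in\operatorname{Tr}(\mathcal K)^\omega$ be nonempty. The sets $N(y,z)$ are pairwise nested or disjoint. The relation $=^*$ partitions each of them into *cones*, and its set of cones carries a member of $\mathcal K^\omega$. These assertions hold because they hold in all finite substructures.

Enumerate $H$, and build a tree with root $H$ as follows. For an unmarked node $X$, let $v_X$ be its first element. The sets $N(v_X,x)$, for $x\in X\setminus\{v_X\}$, form a chain. Take their cones as the children of $X$, with one block for each set. In each block, mark the cone containing $v_X$. Marked nodes have no children.

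The unmarked children of $X$ partition $X\setminus\{v_X\}$. So every element of $H$ is $v_X$ for exactly one unmarked node $X$. Give $X$ the label of $v_X$, and give all marked nodes one new label incomparable with the others.

A labelled embedding $j$ between two such trees induces an embedding $v_X\mapsto v_{j(X)}$ of the structures. To see this, let $y\ne z$, and let $X$ be the lowest common ancestor of their nodes. Then $N(y,z)$ corresponds to the larger of the blocks of $X$ whose unmarked children contain $y$ or $z$. An element lies in $N(y,z)$ exactly when it is $v_X$ or lies in an unmarked child in this block or a smaller one. Its cone is that child if the child is in this block, and is the marked cone otherwise. The map $j$ preserves all these data, and hence all relations $R^*$.

So a bad array of structures gives a bad array of trees. Fact B gives a bad array of labels, which avoids the new label on a subarray. ∎

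**Proof of Theorem 1.** Corollary 5.3 gives (a)⇒(f). Proposition 6.1 gives (f)⇒(c) and (f)⇒(e). The implications (c)⇒(b) and (e)⇒(d)⇒(b) are immediate. The profile bound is Corollary 4.5.

For (b)⇒(a), take a sequence of $n$-pointed structures. We may assume that the constants are distinct. Label the set of constants, and pass to an increasing subsequence. The embeddings between consecutive terms induce permutations of $[n]$. Two partial products of these permutations coincide. The composite embedding between the corresponding terms preserves each constant. ∎

## 7. Two counterexamples

In both proofs we use that a class is wqo if, for each member $F$, the members omitting $F$ are wqo.

### 7.1. Proof of Theorem 3

Adding sufficiently small nonnegative amounts to finitely many vertices of $\Gamma_\alpha$ does not change their adjacencies. So every finite induced subgraph has a *generic* representation, in which no two vertices sum to $0$ or $\alpha$. Such a representation tolerates all small perturbations.

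**Permutation graphs.** Send $t$ to the point $(\cos2\pi t,\ \cos(2\pi t-\pi\alpha))$ of an ellipse. For $s\neq t$, the product of the two coordinate differences is
$$4\sin^2\pi(s-t)\,\sin\pi(s+t)\,\sin\pi(s+t-\alpha).$$
This is negative exactly when $s+t\in(0,\alpha)$ modulo $1$. So a generic finite set induces the inversion graph of a permutation.

**The age is wqo.** Fix a member $F$. Every sufficiently dense subset of the circle contains a copy of $F$. So there are finitely many closed arcs such that every representation of an $F$-free member misses one of them. Fix one, with interior $J$.

Consider the reflections $\iota_0(t)=-t$ and $\iota_1(t)=\alpha-t$. Start with the endpoints of $J$ and the fixed points of the reflections outside $J$. Close this set under applications of $\iota_0,\iota_1$ that stay outside $J$. The resulting set $B$ is finite, because $\iota_1\iota_0$ is an irrational rotation.

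The complement of $B\cup J$ is a finite union of open arcs. Each reflection maps each of these arcs either into $J$ or onto a different one. The resulting graph on the arcs has no cycle, since a cycle would give a nontrivial rotation preserving an arc. So we can parametrize each arc by $(0,1)$ in such a way that these reflections between arcs preserve parameters.

For points $s,t$ of the arcs, $s+t\in\{0,\alpha\}$ now forces equal parameters. By continuity, the adjacency of two points with different parameters depends only on their arcs and the order of their parameters.

Perturb a representation so that it avoids $B$ and has distinct parameters. List the arcs containing its points in order of parameter. This gives a word over a finite alphabet, whose subwords give induced subgraphs, as for letter graphs [Pe]. Higman's lemma shows that the $F$-free members are wqo.

**A bad pointed sequence.** Fix $0<\delta<\min(\alpha,1-\alpha)/4$ and an integer $q>2/\delta$. Put $R=\frac1q\mathbb Z/\mathbb Z$. Two points outside $R$ with the same neighbours in $R$ are at distance less than $\delta$.

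Choose positive integers $n_0,n_1,\dots$ whose fractional parts $\{n_i\alpha\}$ increase strictly within $(0,1/q)$. For $i\ge1$, choose $\epsilon_i\in(0,\delta)$ such that $\alpha-\epsilon_i$ is rational, the points $m(\alpha-\epsilon_i)$ with $|m|\le n_i$ are distinct, and
$$v_i:=\{n_i\alpha\}-n_i\epsilon_i>\{n_{i-1}\alpha\}.$$
Let $G_i$ be induced on a large finite subgroup containing $R$ and $\alpha-\epsilon_i$. It contains $v_i$.

The graph $G_i$ has no twins. Indeed, if its order is $N$, each set $\{u:s+u\in[0,\alpha)\}$ consists of $\lceil\alpha N\rceil$ consecutive elements, and $2\le\lceil\alpha N\rceil\le N-2$. The sets for $s\neq t$ differ in at least four elements, unless $s,t$ are consecutive. In that case they differ in two nonconsecutive elements.

*For $i<j$, no embedding $g:G_i\to G_j$ fixes $R$ pointwise and sends $v_i$ to $v_j$.* Suppose that $g$ fixes $R$ pointwise. Then $g(t)=t+d(t)$ with $|d(t)|<\delta$ and $d(0)=0$. Put $t_m=m(\alpha-\epsilon_i)$. The edges $\{t_m,-t_m\}$ for $m>0$, and $\{-t_m,t_{m+1}\}$, give
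$$d(t_m)+d(-t_m)\ge0,\qquad d(-t_m)+d(t_{m+1})<\epsilon_i\qquad(0\le m<n_i).$$
Hence $d(v_i)<n_i\epsilon_i<v_j-v_i$, so $g(v_i)\neq v_j$.

**The age is not bqo.** Form $H_i$ from $G_i$ by replacing each $t\in R\cup\{v_i\}$ with infinitely many twins $t+\eta$, for small $\eta>0$. This is an induced subgraph of $\Gamma_\alpha$.

Suppose that the age of $H_i$ is contained in that of $H_j$. Embed in $H_j$ the finite part of $H_i$ that keeps $|G_j|+1$ twins of each replaced vertex. For each replaced vertex, some twin lands in an infinite twin class of $H_j$. Keeping one such twin for each gives a copy of $G_i$ in $H_j$. Its projection to $G_j$ is injective, because $G_i$ has no twins. We obtain an embedding $G_i\to G_j$ that carries $R\cup\{v_i\}$ onto $R\cup\{v_j\}$.

The downsets of a bqo are wqo under inclusion. So if the age of $\Gamma_\alpha$ were bqo, infinitely many of the ages of the $H_i$ would form an increasing sequence. Composing the resulting embeddings, as in the proof of (b)⇒(a), gives one that fixes $R$ pointwise and sends $v_i$ to $v_j$ for some $i<j$. This is impossible. ∎

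### 7.2. Proof of Theorem 4

We modify the power graphs of Lozin, Razgon and Zamaraev [LRZ]. Take disjoint finite alphabets $K_0,K_1,\dots$, whose sizes $N_j$ will be chosen below. Colour the successive odd multiples of $2^j$ by a periodic sequence over $K_j$ that contains every two-letter word. Join two positive integers if they are consecutive or have the same colour. Let $\mathcal C$ be the age of this graph.

**The class is wqo.** Every initial segment of the colouring recurs periodically. So for each $F\in\mathcal C$ there is $\ell$ such that any $\ell$ consecutive integers contain a copy of $F$. An $F$-free member is thus a union of maximal runs of fewer than $\ell$ consecutive integers.

Choose $j$ with $2^j\ge\ell$. Each run contains at most one multiple of $2^j$. Replace its colour by $*$, so that the run becomes one of finitely many words. Group the runs containing $*$ according to the replaced colour. The graph is determined by the multiset of words without $*$, together with one multiset of words for each group. By Dickson's and Higman's lemmas these data are wqo, and comparison of the data gives an embedding of the graphs.

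**The profile.** Fix $j\ge1$ and $n\le N_j$, and put $m=\lfloor n/(2^{j+1}+1)\rfloor$. Let $H$ be any graph with $m$ edges and no isolated vertex, and identify its vertices with letters of $K_j$. For each edge, choose an interval between successive odd multiples of $2^j$ whose ends have the corresponding colours. Take these intervals far apart, and add arbitrary vertices to reach size $n$.

Use four labels: added vertex, interval end, odd vertex, and other even vertex. The labelled graph determines $H$. Within the intervals, the edges between odd and even vertices are exactly the path edges, and two ends are adjacent exactly when they have the same colour.

With $p=\lceil m^{3/4}\rceil$, the number of possible $H$ up to isomorphism is at least
$$\frac1{p!}\binom{\binom p2}{m}=m^{m/2-o(m)}.$$
Dividing by the $4^n$ labellings gives
$$\varphi_{\mathcal C}(n)\ge n^{n/2^{j+3}}\qquad(n_j\le n\le N_j),$$
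where the threshold $n_j$ depends only on $j$.

Finally choose $N_0<N_1<\cdots$ so that $N_{j-1}\ge n_j$ and $\varepsilon(n)\le2^{-j-3}$ for all $n\ge N_{j-1}$. Then $\varphi_{\mathcal C}(n)\ge n^{\varepsilon(n)n}$ for every $n\ge N_0$. ∎
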